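\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fA}{\mathfrak A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\title{On the minimal control time of Schr\"odinger equations on contact manifolds with variable frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
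We consider the Schr\"odinger equation of a sub-Laplacian on a closed contact manifold of any dimension, for a metric whose frequencies may vary from point to point. Each Landau level then has a Reeb flow of its own. We prove that the minimal observability time is the longest time for which one of these flows stays unobserved. We assume geometric control, and that the resonances of order at most four are locally constant near the unobserved set. If the coefficients are not analytic, finitely many eigenfunctions may have to be excluded. The formula extends to sums of squares with a symplectic characteristic set. We also show that the minimal time can be determined by an arbitrarily high Landau level, and that control of the lowest level is not sufficient.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $(M,\alpha)$ be a closed connected contact manifold of dimension $2n+1$, and let $g$ be a metric on $\ker\alpha$. Given a smooth positive density $dv$ and a potential $V\in C^\infty(M,\RR)$, let $P$ be the self-adjoint operator defined by
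$$\langle Pu,u\rangle=\int_M\big(|\nabla u|_g^2+V|u|^2\big)\,dv,$$
where $\nabla$ is the horizontal gradient. Fix a continuous function $b$ on $M$, and put
$$\omega=\{b\ne0\},\qquad F=M\setminus\omega.$$
The equation $i\partial_tu=Pu$ is \textit{observable in time} $T\in(0,\infty)$ if there exists $C>0$ such that
\begin{equation}\label{obs}
\|u_0\|^2\le C\int_0^T\|b\,e^{-itP}u_0\|^2\,dt
\end{equation}
for all $u_0\in L^2(M)$. By duality (\cite{lions}), this is equivalent to the exact controllability of $i\partial_tu=Pu+bf$ in time $T$.

For a Riemannian Laplacian, (\ref{obs}) holds for every $T>0$ once every geodesic meets $\omega$ (\cite{lebeau}). Sub-Laplacians behave differently. On the Heisenberg group the equation splits into transport equations along the centre, one for each Landau level (\cite{bgx}), so some solutions travel at finite speed. N. Burq and C. Sun showed that this mechanism produces a positive minimal time.

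\begin{theorem}[\cite{bs}]\label{bs_thm}
Let $P=-\partial_x^2-x^2\partial_y^2$ on $(-1,1)\times\RR/2\pi\ZZ$, with Dirichlet conditions. Let $\omega=(-1,1)\times I$, where $I$ is a finite union of open intervals. Then (\ref{obs}) holds with $b=1_\omega$ if and only if $T$ exceeds the length of the longest interval in the complement of $I$.
\end{theorem}

C. Fermanian Kammerer and C. Letrouit treated a class of nilmanifolds by means of the group Fourier transform. In our normalization of time, their result reads as follows.

\begin{theorem}[\cite{fl}]\label{fl_thm}
Let $M$ be a compact quotient of a group of Heisenberg type whose first layer has dimension $2n$. Let $P$ be its sub-Laplacian plus an analytic potential. For $A\subset M$, let $T_A$ be the time needed for all the curves $t\mapsto x\exp(tnZ)$, with $Z$ a central unit vector, to meet $A$. Let $\omega$ be open and let $b=1_\omega$. Then (\ref{obs}) fails for $T\le T_{\overline\omega}$. It holds for $T>T_\omega$, provided that every horizontal line meets $\omega$.
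\end{theorem}

C. Letrouit and C. Sun (\cite[comments after Theorem 2]{ls}) posed the problem of finding the geometric meaning of the exact minimal time in more general subelliptic settings. In both theorems above, all the Landau levels move along the same curves, and the lowest level is the slowest. On a contact manifold of dimension at least five, different levels move in different directions in general. We show that the answer then involves all of them.

\subsection{Main results}
Let $\pm i\nu_j(x)$, with $0<\nu_1\le\dots\le\nu_n$, be the eigenvalues of $d\alpha|_{\ker\alpha_x}$ with respect to $g$. These \textit{frequencies} are continuous functions on $M$. We call a point \textit{regular} if it has a neighbourhood on which each of the functions
$$m\cdot\nu,\qquad m\in\ZZ^n,\quad |m_1|+\dots+|m_n|\le4,$$
is either identically zero or nowhere zero. For every metric, the set $M_{\rm reg}$ of regular points is open and dense, and $\nu$ is smooth on it. In dimension five, for instance, it contains all points at which $\nu_2/\nu_1\notin\{1,2,3\}$.

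For $a\in[0,\infty)^n\setminus\{0\}$, let $R_a$ be the Reeb vector field of the contact form $\alpha/(a\cdot\nu)$ on $M_{\rm reg}$. Up to sign, it depends only on $\ker\alpha$, $g$ and $a$. When $F\subset M_{\rm reg}$, we define
$$T(a)=\sup\{T\ge0:\ F\text{ contains an orbit segment of }R_a\text{ of duration }T\},$$
with $\sup\emptyset=0$. The Landau level $l\in\NN_0^n$ corresponds to the vector $a=2l+1:=(2l_1+1,\dots,2l_n+1)$, and we set
\begin{equation}\label{Tstar}
T_*=\sup_{l\in\NN_0^n}T(2l+1).
\end{equation}
Finally, let $\cE$ be the span of the eigenfunctions of $P$ which vanish on $\omega$.

\begin{theorem}\label{main_thm}
Assume that $F\subset M_{\rm reg}$.
\begin{enumerate}[(1)]
\item If $T\le T(2l+1)$ for some $l\in\NN_0^n$, then (\ref{obs}) fails on every closed subspace of finite codimension.
\item Assume in addition that
\begin{itemize}
\item[\rm(G1)] $F$ contains no complete normal geodesic of unit speed;
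\item[\rm(G2)] $F$ contains no complete orbit of any of the fields $R_a$.
\end{itemize}
Then the supremum (\ref{Tstar}) is finite and attained, $\cE$ is finite dimensional, and (\ref{obs}) holds on $\cE^\perp$ for every $T>T_*$.
\end{enumerate}
\end{theorem}

If $M$ and the coefficients of $P$ are real analytic, then an eigenfunction which vanishes on a nonempty open set vanishes identically (\cite{bony}). This gives the following.

\begin{corollary}\label{analytic_cor}
Assume that $M,\alpha,g,dv,V$ are real analytic, that $F\subset M_{\rm reg}$, and that {\rm(G1)} and {\rm(G2)} hold. Then the Schr\"odinger equation is observable, and exactly controllable, in time $T$ if and only if $T>T_*$.
\end{corollary}

All the hypotheses on $F$ hold when $F$ lies in a small neighbourhood of a regular point (Lemma \ref{small_sets}). If the ratios $\nu_j/\nu_1$ are constant, as they are in dimension three and for Levi metrics of CR manifolds, then $M_{\rm reg}=M$ and the fields $R_a$ are proportional. In that case $T_*=T(1,\dots,1)$, as in Theorems \ref{bs_thm} and \ref{fl_thm}. In general, no finite set of levels suffices in (\ref{Tstar}), even on a fixed manifold.

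\begin{theorem}\label{examples_thm}
There is a real analytic contact sub-Riemannian five-manifold, with $M_{\rm reg}=M$, which has the following properties.
\begin{enumerate}[(1)]
\item Let $l\in\NN_0^2$ be such that $2l_1+1$ and $2l_2+1$ are coprime. Then there is a closed set $F$ with nonempty interior, satisfying {\rm(G1)} and {\rm(G2)}, for which the supremum (\ref{Tstar}) is attained at $l$ only.
\item For every $\delta>0$ there is a closed set $F$ with nonempty interior such that $T(1,1)<\delta$, while (\ref{obs}) fails for all $T$.
\end{enumerate}
\end{theorem}

\begin{remark}
We make no claim when $F$ contains non-regular points, where we expect transitions between Landau levels. We also do not claim that {\rm(G1)} is necessary; on nilmanifolds, Theorem \ref{fl_thm} assumes less. Condition {\rm(G2)} is close to necessary. Indeed, the directions of the vectors $2l+1$ are dense, so if it fails for an open set of $a$, then (\ref{obs}) fails for all $T$. The space $\cE$ is kept in the smooth case because unique continuation can fail for sums of squares with a smooth zeroth order term (\cite{bahouri}).
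\end{remark}

\subsection{Landau levels and defect measures}
Reeb dynamics appear in the spectral theory of contact sub-Laplacians in \cite{melrose,cht,ar} for dimension three, and in \cite{benedetto} for contact metric structures. In \cite{letrouit}, quantum limits on flat models are decomposed by a joint spectral calculus, and it is remarked that Reeb invariance should not be expected for variable frequencies. On groups of Heisenberg type, a transport equation for each Landau level was obtained in \cite{ff}.

Our proof uses several known ideas. The normal form of Sect.~\ref{nf_sect} is of the kind used in \cite{melrose,cht}, and in \cite{morin} for magnetic wells. Symbols corrected near the characteristic set are used in \cite{as,ar}, and the commutator with a dilation in \cite{bs}. The passage from high frequencies to (\ref{obs}) follows \cite{blr,lebeau,bz}.

The new ingredient is a variant of the microlocal defect measure of \cite{gerard}. It records a point of the cosphere bundle, an effective Planck constant $\eps\ge0$, and the values of some almost conserved actions. It satisfies one transport equation (Proposition \ref{transport}). On $\{\eps>0\}$ this equation describes the individual Landau levels. On $\{\eps=0\}$ it describes the mass which escapes to infinitely high levels, at any rate.

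\section{Preliminaries}
\subsection{Notations}\label{notations}
Until Sect.~\ref{contact_sect} we work in a more general setting. Let $M$ be a closed manifold of dimension $d$ with a smooth positive density, let $X_1,\dots,X_N$ be smooth real vector fields, and put
$$P=\sum_jX_j^*X_j+V,\qquad \eta_j(x,\xi)=\langle\xi,X_j(x)\rangle,\qquad p=\sum_j\eta_j^2.$$
Adding a constant to $V$, we may suppose that $V\ge1$. We assume throughout that
\begin{itemize}
\item[(S)] $\Sigma=\{p=0\}$ is a symplectic submanifold of $T^*M\setminus0$ of codimension $2n>0$, and the $d\eta_j$ span its conormal bundle.
\end{itemize}
We write $H_fg=\{f,g\}=\partial_\xi f\cdot\partial_xg-\partial_xf\cdot\partial_\xi g$, and use the same notation on the symplectic manifold $\Sigma$. We fix a Riemannian norm $|\xi|$. For a conic set $A$ we put $A_1=A\cap S^*M$, and we identify functions on $S^*M$ with functions homogeneous of degree zero.

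The space $S^{m,k}$ consists of the smooth functions on $T^*M\setminus0$ which are homogeneous of degree $m$ and vanish to order $k$ on $\Sigma$. The \textit{Hessian} of $q\in S^{m,2}$ at $\sigma\in\Sigma$ is the quadratic part of its Taylor expansion, viewed as a form on the symplectic orthogonal of $T_\sigma\Sigma$. If $q,q'\in S^{2,2}$, then $\{q,q'\}\in S^{3,2}$, and its Hessian is the Poisson bracket of their Hessians.

The Hessian of $p$ is positive definite. In suitable linear symplectic coordinates it equals $\sum_j\beta_j(\sigma)(s_j^2+t_j^2)$, where $0<\beta_1\le\dots\le\beta_n$ are continuous and homogeneous of degree one. We define the open cone $\Sigma_{\rm reg}\subset\Sigma$ as we defined $M_{\rm reg}$, with $\beta$ in place of $\nu$. On it the multiplicities of the $\beta_j$ are locally constant, so $\beta$ is smooth.

Let $K$ be the part of $\Sigma$ lying over $F$, and suppose that $K\subset\Sigma_{\rm reg}$. We define $T(a)$ as the supremum of the durations of the integral curves of $H_{a\cdot\beta}$ contained in $K$, and we define $T_*$ by (\ref{Tstar}). The conditions of Theorem \ref{main_thm} become:
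\begin{itemize}
\item[(G1)] every maximal integral curve of $H_p$ in $\{p=1\}$ passes over $\omega$;
\item[(G2)] $K$ contains no complete integral curve of any $H_{a\cdot\beta}$, $a\in[0,\infty)^n\setminus\{0\}$.
\end{itemize}
The flow of $H_{a\cdot\beta}$ commutes with dilations and preserves $a\cdot\beta$, and $K\cap\{a\cdot\beta=1\}$ is compact. Hence an integral curve can be continued for as long as it stays in $K$, and we may take limits of such curves. It follows that $T(a)$ is attained when it is finite and positive, that it is upper semicontinuous in $a$, and that (G2) is equivalent to the finiteness of all the $T(a)$. Since $T(ca)=T(a)/c$, condition (G2) implies that
\begin{equation}\label{decay}
T(a)\le C/|a|.
\end{equation}

\subsection{Operators with multiple characteristics}
Let $\Psi^m$ be the space of classical pseudodifferential operators of order $m$. We identify functions with half-densities. We fix a linear quantization $\Op$ of homogeneous symbols such that $\Op(f)$ has zero subprincipal symbol, $\Op(f)^*=\Op(\bar f)$, and $\Op(f)$ is microsupported in $\supp f$. It is obtained by patching local Weyl quantizations. Then $P-\Op(p)\in\Psi^0$. If $A$ and $B$ have zero subprincipal symbols, so does $i[A,B]$, and its principal symbol is the Poisson bracket of theirs. We put $Z_j=\Op(\eta_j)$ and $\Lambda=\Op(|\xi|)$, and we write $Z^w$ for a word of length $|w|$ in the $Z_j$.

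By (S), the $X_j$ and their first brackets span $TM$. The estimates of Rothschild and Stein (\cite[Theorems 16, 17]{rs}) therefore give, by induction on $|w|$,
\begin{equation}\label{RS}
\|Z^wv\|\le C_w\|P^{|w|/2}v\|,\qquad\|v\|_{H^{1/2}}\le C\|P^{1/2}v\|.
\end{equation}
In particular, $P$ has compact resolvent and $e^{-itP}$ preserves $C^\infty(M)$.

Following \cite{bdm}, let $N^{m,k}$ consist of the $A\in\Psi^m$ whose local symbols $\sum_ja_{m-j}$ are such that $a_{m-j}$ vanishes to order $k-2j$ on $\Sigma$. Thus $N^{m,k}=\Psi^m$ for $k\le0$. The definition is independent of the coordinates, and is the same for standard and Weyl symbols. The composition formula gives
\begin{equation}\label{calculus}
\begin{gathered}
N^{m,k}N^{m',k'}\subset N^{m+m',k+k'},\qquad N^{m,k}\cap\Psi^{m-1}=N^{m-1,k-2},\\
[\Psi^{m'},N^{m,k}]\subset N^{m+m'-1,k-1}.
\end{gathered}
\end{equation}
Note that $\Op(S^{m,k})\subset N^{m,k}$ for $k\le4$.

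Let $\fA$ be the $*$-algebra of families of operators, depending on $h>0$, which is generated by $\Psi^0$, the scalar $h$, and the $hZ_j$. Its elements are the finite sums of terms $h^jBZ^w$ with $B\in\Psi^0$ and $j\ge|w|$.

\begin{lemma}\label{division}
Let $m\ge k\ge0$ be integers.
\begin{enumerate}[(1)]
\item We have $h^{2m-k}N^{m,k}\subset\fA$.
\item If $k\ge1$, then $h^kN^{k,k+1}$ lies in the span of $N^{0,1}\fA$ and $h\fA$.
\item If $A\in N^{2,2}$, then $|\langle Av,v\rangle|\le C\langle Pv,v\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the $X_j$ and $[X_j,X_{j'}]$ span $TM$, every element of $\Psi^1$ is a sum of terms $BZ^w$ with $B\in\Psi^0$ and $|w|\le2$. Hence $h^{2m}\Psi^m\subset\fA$, which is (1) for $k=0$.

By (S) and Taylor's formula, the principal symbol of $A\in N^{m,k}$ is a sum of products of $k$ of the $\eta_j$, with smooth homogeneous coefficients. By (\ref{calculus}),
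$$A\in\sum_{|w|=k}\Psi^{m-k}Z^w+N^{m-1,k-2}.$$
This decomposition holds for all $m$ and all $k\ge1$, and (1) follows by induction on $k$. For (2), apply it to $A\in N^{k,k+1}$ and note that $\Psi^{-1}Z_j\subset N^{0,1}$. For (3), it gives $A\in\sum Z_j\Psi^0Z_{j'}+\Psi^1$, and we use (\ref{RS}).
\end{proof}

\subsection{A local normal form}\label{nf_sect}
Fix a connected component $U$ of $\Sigma_{\rm reg}$. If $\sum|m_j|\le4$, the zero set of $m\cdot\beta$ in $U$ is open and closed, so it is empty or equal to $U$. We call a monomial $z^k\bar z^{k'}$ on $\CC^n$ \textit{resonant} if $(k-k')\cdot\beta\equiv0$ on $U$. We give $\CC^n$ the symplectic structure with $\{z_j,z_k\}=0$ and $\{z_j,\bar z_k\}=2i\delta_{jk}$, and we declare the $z_j$ to be homogeneous of degree $\frac12$.

\begin{proposition}\label{normal_form}
A conic neighbourhood in $T^*M$ of any $\sigma_0\in U$ can be identified with a conic neighbourhood of $(\sigma_0,0)$ in $\Sigma\times\CC^n$, by a homogeneous symplectomorphism which is the identity on $\Sigma$, in such a way that
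$$p(\sigma,z)=\sum_j\beta_j(\sigma)|z_j|^2+p_3(\sigma,z)+p_4(\sigma,z)+O(|z|^5).$$
Here $p_k$ is a combination of resonant monomials of degree $k$, with coefficients depending on $\sigma$.
\end{proposition}

\begin{proof}
There are homogeneous symplectic coordinates near $\sigma_0$ in which $\xi_d>0$ and $\Sigma=\{x_j=\xi_j=0,\ j\le n\}$ (\cite[Sect.~21.2]{hormander}). Put $z_j=\xi_d^{1/2}x_j+i\xi_d^{-1/2}\xi_j$ for $j\le n$, and replace $x_d$ by $x_d+\sum_{j\le n}x_j\xi_j/(2\xi_d)$. This identifies a conic neighbourhood of $\sigma_0$ with one in the symplectic product $\Sigma\times\CC^n$.

The multiplicities of the $\beta_j$ are constant on $U$. Hence there is a smooth family $A(\sigma)$ of linear symplectic maps, homogeneous of degree zero, which brings the Hessian of $p$ to the form $p_2=\sum\beta_j|z_j|^2$. After a constant linear change, $A(\sigma_0)$ is the identity. Then $A(\sigma)$ is the time-one map of a quadratic form $f_2(\sigma,\cdot)$ which depends smoothly on $\sigma$. The time-one map of $H_{f_2}$ on the product is homogeneous, and has the form
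$$(\sigma,z)\mapsto\big(\sigma+O(|z|^2),\,A(\sigma)z+O(|z|^3)\big).$$
We may thus assume that $p=p_2+O(|z|^3)$.

Next let $k=3$, and then $k=4$. Let $f_k(\sigma,z)$ be a real form of degree $k$ in $(z,\bar z)$, homogeneous of total degree one. Then
$$p\circ\exp H_{f_k}=p-\sum_j\beta_j\{|z_j|^2,f_k\}+O(|z|^{k+1}).$$
The operator $\sum_j\beta_j\{|z_j|^2,\cdot\}$ multiplies $z^{k'}\bar z^{k''}$ by $-2i(k'-k'')\cdot\beta$. For a non-resonant monomial of degree at most four, this factor vanishes nowhere on $U$. So $f_k$ can be chosen to remove all non-resonant monomials of degree $k$.
\end{proof}

\subsection{Almost conserved actions}\label{actions_sect}
Choose a basis $c^1,\dots,c^r$ of the span of $\{\beta(\sigma):\sigma\in U\}\subset\RR^n$ among the vectors $\beta(\sigma)$. Each $c^i$ has positive entries. On $U$ we write
$$\beta=\sum_i\gamma_ic^i,$$
where the $\gamma_i$ are smooth and homogeneous of degree one. In a chart of Proposition \ref{normal_form}, consider the functions $\sum_jc^i_j|z_j|^2$. They Poisson commute with all resonant monomials, because $m\cdot\beta\equiv0$ implies $m\cdot c^i=0$. In particular $c^i_j=c^i_k$ whenever $\beta_j\equiv\beta_k$, so their Hessians do not depend on the chart.

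Fix an open cone $W\subset U$ such that $W_1$ is relatively compact in $U_1$.

\begin{lemma}\label{actions}
There are real symbols $\iota_1,\dots,\iota_r\in S^{1,2}$ with the following properties.
\begin{enumerate}[(1)]
\item The Hessians of $p,\iota_1,\dots,\iota_r$ Poisson commute at every point of $\Sigma$. On $W$, the Hessian of $\iota_i$ is $\sum_jc^i_j|z_j|^2$.
\item $H_p\iota_i$ vanishes to order five on $W$.
\item Let $f\in C^\infty(\Sigma)$ be homogeneous of degree $m$ and supported in $W$. Then $f$ has an extension $\tilde f\in S^{m,0}$ with $\Sigma\cap\supp\tilde f\subset W$ and
$$H_p\tilde f-\sum_i\{\gamma_i,f\}\,\iota_i\in S^{m+1,3}.$$
Here $\{\gamma_i,f\}$ is computed on $\Sigma$, and then extended homogeneously in any way.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $f$ is a homogeneous function on $U$ supported in one chart. Extend it so that it is independent of $z$ near $\Sigma$, and cut it off away from $\Sigma$. Then
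\begin{equation}\label{guiding}
H_p\tilde f=\sum_j\{\beta_j,f\}|z_j|^2+O(|z|^3)=\sum_i\{\gamma_i,f\}\sum_jc^i_j|z_j|^2+O(|z|^3).
\end{equation}
Once (1) is known, this gives (3) by a partition of unity on $\Sigma$.

Take finitely many functions $\chi_k$ of degree zero on $U$, each supported in a chart, whose sum is $1$ on $W$. Let $\tilde\chi_k$ be the extensions just described, and let $\chi=\sum\tilde\chi_k$. On $\Sigma$, the $d\tilde\chi_k$ annihilate the symplectic orthogonal of $T\Sigma$, so $\chi-1$ vanishes to order two on $W$. Put $\chi_k'=(2-\chi)\tilde\chi_k$. Then $\sum\chi'_k-1=-(1-\chi)^2$ vanishes to order four on $W$, and $H_p\chi'_k$ vanishes to order two on $\Sigma$ by (\ref{guiding}).

Let $\iota_i^k$ be the function $\sum_jc^i_j|z_j|^2$ of the $k$-th chart, and set $\iota_i=\sum_k\chi_k'\iota_i^k$. Then (1) holds. Near a point of $W$ in the chart $k_0$,
$$H_p\iota_i=\sum_k\chi_k'H_p\iota_i^k+\sum_k(H_p\chi_k')(\iota_i^k-\iota_i^{k_0})+\iota_i^{k_0}H_p\Big(\sum_k\chi'_k\Big).$$
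The first sum vanishes to order five by Proposition \ref{normal_form}. So does the second, since $\iota_i^k-\iota_i^{k_0}$ vanishes to order three. The last term vanishes to order six, because $H_p$ preserves the order of vanishing on $\Sigma$.
\end{proof}

Put $I_i=\Op(\iota_i)\in N^{1,2}$. The operator $i[P,I_i]$ has zero subprincipal symbol, and its principal symbol vanishes to order five on $W$. Hence, microlocally near each point of $W$,
\begin{equation}\label{PI}
i[P,I_i]\in\Op(e_i)+N^{2,5}
\end{equation}
for some $e_i$ of degree zero. Since $\Psi^0\cap N^{2,5}=N^{0,1}$, the restriction of $e_i$ to $W$ is a well-defined smooth function. Its value will not matter.

\section{The minimal time}
This section and the next one prove the following statement, which contains Theorem \ref{main_thm} (see Sect.~\ref{contact_sect}).

\begin{theorem}\label{general_thm}
Let $P$ satisfy {\rm(S)}, and assume that $K\subset\Sigma_{\rm reg}$. Then both assertions of Theorem \ref{main_thm} hold, with $T(a)$, {\rm(G1)} and {\rm(G2)} as in Sect.~\ref{notations}.
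\end{theorem}

The compact set $K_1$ meets only finitely many components $U$ of $\Sigma_{\rm reg}$, and each $K_1\cap U$ is compact. Whenever a component $U$ is fixed, we choose $W\supset K\cap U$ in Sect.~\ref{actions_sect}.

\subsection{Limit measures}
\begin{definition}
A family $u_h\in C^\infty(M)$, indexed by a sequence $h\to0$, is \textit{admissible} if $\|u_h\|=1$, $u_h\to0$ weakly, and $\limsup_h\|(h^2P)^ku_h\|\le4^k$ for all $k\in\NN_0$.
\end{definition}

Fix such a family and a time $T>0$, and put $u_h(t)=e^{-itP}u_h$. By (\ref{RS}), $\|Au_h(t)\|$ is bounded uniformly in $h$ and $t$ for each $A\in\fA$. Fix a free ultrafilter on the index set; limits of bounded sequences are taken along it. Let $\cD$ be the space of sequences $(Au_h(\cdot))_h$, where $A$ is a polynomial in $t$ with coefficients in $\fA$. We equip it with the form
$$\langle v,v'\rangle=\lim_h\int_0^T\langle v_h(t),v_h'(t)\rangle\,dt$$
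and divide by the null vectors. Since $\|Av\|^2=\langle v,A^*Av\rangle$, the algebra $\fA$ acts on the pre-Hilbert space $\cD$, and $h\fA$ acts as zero. Let $u\in\cD$ be the class of $(u_h(\cdot))$. We name the following operators on $\cD$:
$$\hat f=\Op(f)\quad(f\in S^{0,0}),\qquad\hat q=h^2\Op(q)\quad(q\in S^{2,2}),$$
$$\eps=h^2\Lambda,\qquad Q=h^2P=\hat p,\qquad J_i=h^2\Op(|\xi|\iota_i).$$
We say that the family \textit{concentrates} if $\hat fu=0$ for all $f\in S^{0,1}$.

\begin{lemma}\label{relations}
The following relations hold on $\cD$.
\begin{enumerate}[(1)]
\item The map $f\mapsto\hat f$ is a $*$-homomorphism on $S^{0,0}$, and $\hat f$, $\eps$ commute with $\fA$. Also, $\widehat{fq}=\hat f\hat q$.
\item We have $\eps\hat f=0$ for $f\in S^{0,1}$, and $\eps\hat q=0$ for $q\in S^{2,3}$.
\item If the Hessians of $q,q'\in S^{2,2}$ Poisson commute on $\Sigma$, then $\hat q$ and $\hat q'$ commute.
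\item If the family concentrates, then $h^kN^{k,k+1}$ acts as zero for all $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
An operator in $\Psi^{-1}$ is compact, so it annihilates $u$ by weak convergence and dominated convergence. The space $\Psi^{-1}$ is an ideal of $\Psi^0$, and $\Psi^0$ commutes with the $hZ_j$ modulo $h\fA$. Hence $\Psi^{-1}$ acts as zero on $\cD$. The commutators of $h^2\Lambda$ with the generators of $\fA$ lie in $h^2\Psi^0+h^3\Psi^1\subset h\fA$. Finally, $\Op(fq)-\Op(f)\Op(q)\in N^{1,1}$. This proves (1).

The operators in (2), and the commutator in (3), lie in $h^2N^{1,1}$ or in $h^4N^{3,3}$. Both spaces are contained in $h\fA$ by Lemma \ref{division}(1). If the family concentrates, then $N^{0,1}$ acts as zero by (1), so (4) follows from Lemma \ref{division}(2).
\end{proof}

Thus $t$, the $\hat f$, $\eps$, $Q$ and the $J_i$ generate a commutative $*$-algebra $\mathcal C$. We claim that its elements are bounded on $\mathcal Cu$. For $v=Bu$ with $B\in\mathcal C$,
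$$\|Q^kv\|^2=\langle Q^{2k}u,B^*Bu\rangle\le C_B4^{2k}.$$
The sequence $\|Q^kv\|$ is logarithmically convex, so $\|Qv\|\le4\|v\|$. By Lemma \ref{division}(3), the quadratic forms of the symmetric operators $\eps$ and $J_i$ are bounded by a multiple of that of $Q$. The remaining generators are clearly bounded, which proves the claim.

Let $\mu$ be the joint spectral measure of $\mathcal C$ in the vector $u$. It is a compactly supported positive measure in the variables
$$(t,\rho,\eps,Q,J)\in[0,T]\times S^*M\times[0,\infty)\times\RR\times\RR^r.$$
Its marginal in $t$ is Lebesgue measure. Its marginal in $(t,\rho,\eps,Q)$ does not depend on $U$, and is defined without any choice of $U$. By uniform approximation of $|b|^2$,
\begin{equation}\label{bmass}
\lim_h\int_0^T\|bu_h(t)\|^2dt=\int|b|^2d\mu.
\end{equation}
By Lemma \ref{relations}(2), $\rho\in\Sigma$ wherever $\eps>0$ on $\supp\mu$. The family concentrates exactly when $\rho\in\Sigma$ on all of $\supp\mu$. The same construction without the time variable, applied to $u_h(0)$, gives a probability measure $\mu_0$.

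For $a\in[0,\infty)^n$ we put $c(a)=(c^1\cdot a,\dots,c^r\cdot a)$, so that $c(a)\cdot\gamma=a\cdot\beta$ on $U$.

\begin{lemma}\label{quantization}
Let $(t,\rho,\eps,Q,J)\in\supp\mu$, with $\rho\in W_1$.
\begin{enumerate}[(1)]
\item If $\eps>0$, then $J=\eps\,c(2l+1)$ for some $l\in\NN_0^n$.
\item If the family concentrates, then $J=c(a)$ and $Q=a\cdot\beta(\rho)$ for some $a\in[0,\infty)^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a chart of Proposition \ref{normal_form} around $\rho$ which meets $\Sigma$ inside $W$. Let $\chi$ be a real function of degree zero, supported in the chart and equal to $1$ near $\rho$. Put
$$w_j=\chi|\xi|^{1/2}z_j\in S^{1,1},\qquad A_j=h\Op(w_j),\qquad L_j=h^2\Op(|w_j|^2).$$
By Lemma \ref{relations}, the $L_j$ commute with each other and with $\mathcal C$. We adjoin them to $\mathcal C$. The argument above applies to the enlarged algebra $\mathcal C'$, and gives a joint spectral measure $\mu'$ whose compact support projects onto $\supp\mu$.

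On $\Sigma$ we have $\{w_j,\bar w_j\}=2i\chi^2|\xi|$. Put $\delta=\hat\chi^2\eps$. The symbolic calculus and Lemma \ref{relations}(2) give $A_j^*A_j=L_j-\delta$ and $A_jA_j^*=L_j+\delta$. Since $\delta$ is central, induction on $k$ gives
$$(A_j^*)^kA_j^k=(L_j-\delta)(L_j-3\delta)\cdots(L_j-(2k-1)\delta).$$
The left side is nonnegative on $\mathcal C'u$, so all these products are nonnegative on $\supp\mu'$. Therefore $L_j\ge0$ on $\supp\mu'$, and $L_j$ is an odd multiple of $\delta$ wherever $\delta>0$.

Finally, the symbols
$$\chi^2|\xi|\iota_i-\sum_jc^i_j|w_j|^2,\qquad\chi^2p-\sum_j|\xi|^{-1}\beta_j|w_j|^2$$
belong to $S^{2,3}$. Consider a point of $\supp\mu'$ above the given point. By Lemma \ref{relations}(2) in case (1), and by Lemma \ref{relations}(4) in case (2), we have $J=c(L)$ and $Q=L\cdot\beta(\rho)$ there. Both assertions follow.
\end{proof}

\subsection{The transport equation}
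Write the points of $U$ as $\sigma=\eps\rho$, with $\eps>0$ and $\rho\in U_1$. By homogeneity,
$$H_{\gamma_i}=D_i+\kappa_i(\rho)\,\eps\partial_\eps,$$
where $D_i$ is a vector field and $\kappa_i$ is a function on $U_1$. On $W_1\times\RR\times\RR^r$ we define the vector field
$$\cV=\sum_iJ_iD_i+(\kappa\cdot J)\,(\eps\partial_\eps+J\cdot\partial_J).$$

\begin{proposition}\label{transport}
Let $\psi(t,\rho,\eps,J)$ be smooth on $[0,T]\times W_1\times\RR\times\RR^r$. Suppose that it vanishes for $t=T$, and for $\rho$ outside a compact subset of $W_1$. Assume either that $\psi/\eps$ is smooth, or that the family concentrates. Then
\begin{equation}\label{transport_eq}
\int\big(\eps\partial_t\psi+\cV\psi+(\kappa\cdot J)\psi+\eps^2e\cdot\partial_J\psi\big)\,d\mu=-\int\eps\,\psi|_{t=0}\,d\mu_0.
\end{equation}
\end{proposition}

\begin{proof}
In both cases, only points with $\rho\in\Sigma$ contribute to the integrals. By $C^1$ approximation of $\psi/\eps$ or of $\psi$ on compact sets, we may take
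$$\psi=\theta(t)f_0(\rho)\,\eps^kJ_{i_1}\cdots J_{i_s}.$$
Here $\theta$ is a polynomial with $\theta(T)=0$, $f_0\in C_0^\infty(W_1)$, and $k\ge1$ unless the family concentrates. Put
$$m=k+s+1,\qquad f=|\xi|^mf_0,\qquad G=\Op(\tilde f)\,I_{i_1}\cdots I_{i_s},$$
with $\tilde f$ as in Lemma \ref{actions}. The Schr\"odinger equation gives
\begin{equation}\label{heisenberg}
\int_0^T\big\langle h^{2m}(\theta'G+\theta\,i[P,G])u_h(t),u_h(t)\big\rangle dt=-\theta(0)\langle h^{2m}Gu_h,u_h\rangle.
\end{equation}

We identify the limit of each term by the following rule. Let $B\in\Psi^m$ have principal symbol $|\xi|^mb_0$, and let $s'\le m$. Since $\Lambda I_j-\Op(|\xi|\iota_j)\in N^{2,3}$, formula (\ref{calculus}) shows that
\begin{equation}\label{rule}
BI_{j_1}\cdots I_{j_{s'}}-\Op(b_0)\Lambda^{m-s'}\Op(|\xi|\iota_{j_1})\cdots\Op(|\xi|\iota_{j_{s'}})\in N^{m+s',2s'+1}.
\end{equation}
If $s'<m$, then $h^{2m}N^{m+s',2s'+1}\subset h\fA$. If $s'=m$, this space acts as zero when the family concentrates, by Lemma \ref{relations}(4). In these cases $h^{2m}BI_{j_1}\cdots I_{j_{s'}}$ acts as $\hat b_0\,\eps^{m-s'}J_{j_1}\cdots J_{j_{s'}}$. Under our assumptions, this covers every $s'\le s+1$.

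With $s'=s<m$, the rule shows that $h^{2m}G$ acts as $f_0\eps^{k+1}J_{i_1}\cdots J_{i_s}$, both on $\cD$ and at $t=0$. This yields the term $\eps\partial_t\psi$ and the right side of (\ref{transport_eq}).

We expand $i[P,G]$ by the Leibniz rule. The subprincipal symbol of $i[P,\Op(\tilde f)]$ is zero, and that of $\Op(\{\gamma_i,f\})I_i$ vanishes on $\Sigma$. So Lemma \ref{actions}(3) gives
$$i[P,\Op(\tilde f)]\in\sum_i\Op(\{\gamma_i,f\})\,I_i+N^{m+1,3}.$$
For the other factors we use (\ref{PI}), which is allowed because $\Sigma\cap\supp\tilde f\subset W$. All the resulting remainders lie in $N^{m+s+1,2s+3}$. This is the space in (\ref{rule}) with $s'=s+1$, so they do not contribute to the limit.

Since $\{\gamma_i,f\}=|\xi|^m(D_if_0+m\kappa_if_0)$, the commutator with $\Op(\tilde f)$ contributes
$$\theta\sum_iJ_i(D_if_0+m\kappa_if_0)\,\eps^kJ_{i_1}\cdots J_{i_s}=\cV\psi+(\kappa\cdot J)\psi.$$
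By the rule with $s'=s-1$, the terms containing $\Op(e_i)$ contribute $\eps^2e\cdot\partial_J\psi$. Thus (\ref{transport_eq}) is the limit of (\ref{heisenberg}).
\end{proof}

The set $\{c(2l+1):l\in\NN_0^n\}$ is closed and discrete, because $c^1$ has positive entries. For $l\in\NN_0^n$, restrict $\mu$ to $\{\rho\in W_1,\ \eps>0,\ J=\eps\,c(2l+1)\}$, and let $\mu^l$ be the image of this restriction in the variables $(t,\sigma)$, where $\sigma=\eps\rho$. We define $\mu_0^l$ from $\mu_0$ in the same way, and we put $E_l=(2l+1)\cdot\beta$.

\begin{corollary}\label{levels}
If $\phi\in C_0^\infty([0,T]\times W)$ vanishes for $t=T$, then
$$\int(\partial_t+H_{E_l})\phi\,d\mu^l=-\int\phi|_{t=0}\,d\mu_0^l.$$
\end{corollary}

\begin{proof}
Choose $\zeta\in C_0^\infty(\RR^r)$ which equals $1$ near $c(2l+1)$ and vanishes near the other points of the discrete set above. Apply Proposition \ref{transport} to
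$$\psi=\eps^{-1}\phi(t,\eps\rho)\,\zeta(J/\eps),$$
extended by zero to $\eps\le0$. This function vanishes near $\eps=0$. Lemma \ref{quantization}(1) holds for $\mu_0$ as well, with the same proof. It shows that $\zeta(J/\eps)$ selects the required parts of $\mu$ and $\mu_0$, and that $\partial_J\psi=0$ on $\supp\mu$. Moreover $\cV\psi+(\kappa\cdot J)\psi=\eps^{-1}\cV(\eps\psi)$. The field $\eps^{-1}\cV$ annihilates $J/\eps$, and acts on functions of $\sigma$ as $\sum_i(J_i/\eps)H_{\gamma_i}$. This is $H_{E_l}$ when $J/\eps=c(2l+1)$.
\end{proof}

\subsection{The lower bound}
\begin{proof}[Proof of Theorem \ref{general_thm}(1)]
Let $0<T\le T(2l+1)$, and let $\Phi_t$ be the flow of $H_{E_l}$. There is $\sigma_0=(x_0,\xi_0)$ with $E_l(\sigma_0)=1$ such that $\Phi_t(\sigma_0)\in K$ for $0\le t\le T$. Let $U$ be the component which contains this curve.

Take coordinates centred at $x_0$ in which the density is Lebesgue measure, and a cutoff $\chi$ equal to $1$ near $0$. For a unit vector $v\in\mathcal S(\RR^d)$, let $u_h[v]$ be the wave packet
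$$u_h[v](x)=h^{-d/2}\chi(x)\,e^{ix\cdot\xi_0/h^2}\,v(x/h).$$
These packets tend weakly to zero, and their norms tend to $1$. Taylor expansion of Weyl symbols at $\sigma_0$ gives, for $f\in S^{m,0}$ and $q\in S^{2,2}$,
$$h^{2m}\Op(f)u_h[v]=f(\sigma_0)u_h[v]+O(h),\qquad h^2\Op(q)u_h[v]=u_h[q_2^wv]+O(h).$$
Here $q_2^w$ is the Weyl quantization of the quadratic Taylor polynomial of $q$ at $\sigma_0$. Likewise $(h^2P)^ku_h[v]=u_h[(p_2^w)^kv]+O(h)$.

The real and imaginary parts of the $dz_j(\sigma_0)$ form part of a system of linear symplectic coordinates on $\RR^{2d}$. Applying a metaplectic operator to a Hermite function, we find $v$ such that $(|dz_j|^2)^wv=(2l_j+1)v$ for all $j$. Then $p_2^wv=v$, so the normalized packets $u_h$ are admissible. The measure $\mu_0$ is the unit mass at
$$\rho=\sigma_0/|\xi_0|,\qquad\eps=|\xi_0|,\qquad Q=1,\qquad J=|\xi_0|\,c(2l+1).$$
Thus $\mu_0^l$ is the unit mass at $\sigma_0$.

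Let $0\le\phi_0\le1$ be supported near $\sigma_0$, with $\phi_0(\sigma_0)=1$. Corollary \ref{levels}, applied to $(T-t)\,\phi_0\circ\Phi_{-t}$, gives
$$\int\phi_0\circ\Phi_{-t}\,d\mu^l=T.$$
This is the total mass of $\mu$. Shrinking the support of $\phi_0$, we see that $\mu$ is carried by points with $\eps\rho=\Phi_t(\sigma_0)$. These lie over $F$, so the limit (\ref{bmass}) is zero. Since $u_h\to0$ weakly, its distance to any closed subspace of finite codimension tends to zero. Hence (\ref{obs}) fails on every such subspace.
\end{proof}

\subsection{The upper bound at high frequency}
We shall use the following elementary fact twice. Let $Y$ be a smooth vector field and $k$ a smooth real function on a manifold. Let $\lambda$ be a positive Radon measure such that $\int(Y+k)\psi\,d\lambda=0$ for all test functions $\psi$. Then $\supp\lambda$ is invariant under the local flow $\Phi_s$ of $Y$. Indeed, for small $s$ the integral of $\exp\big(\int_0^sk\circ\Phi_{s'}\,ds'\big)\,\psi\circ\Phi_s$ against $\lambda$ does not depend on $s$.

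\begin{proposition}\label{high_freq}
Assume that $K\subset\Sigma_{\rm reg}$, that {\rm(G1)} and {\rm(G2)} hold, and that $T>T_*$. Then there are $C,h_0>0$ such that (\ref{obs}) holds for all $h\le h_0$ and all $u_0$ in the range of $1_{[1/4,4]}(h^2P)$.
\end{proposition}

\begin{proof}
Otherwise there are unit vectors $u_h$ in these ranges, with $h\to0$, such that $\int_0^T\|bu_h(t)\|^2dt\to0$. They form an admissible family. By (\ref{bmass}), $\mu$ is supported over $F$, and $Q\ge\frac14$ on its support. We show that $\mu=0$, which is absurd because its mass is $T$.

\textit{Step 1: the family concentrates.} Let $\sigma\in\{p=1\}$. By (G1), $\exp(s_0H_p)\sigma$ lies over $\omega$ for some $s_0\in\RR$. Let $\phi\ge0$ be a bump function on $\{p=1\}$ with $\phi(\sigma)>0$. We take its support so small that $\phi\circ\exp(-s_0H_p)$ is supported over $\omega$. Let $f$ be the extension, homogeneous of degree one, of
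$$\int_0^{s_0}\phi\circ\exp(-sH_p)\,ds.$$
It is supported away from $\Sigma$. Hence $h^2\Op(f)\in h\fA$ and $i[P,\Op(f)]-\Op(H_pf/p)P\in N^{1,1}$. Integrating the time derivative of $\langle h^2\Op(f)u_h(t),u_h(t)\rangle$, we obtain
$$\int(H_pf/p)\,Q\,d\mu=0.$$
On $\{p=1\}$ we have $H_pf=\phi-\phi\circ\exp(-s_0H_p)$, and the second term does not contribute to the integral. So $\mu$ vanishes near the ray through $\sigma$. It follows that $\rho\in K_1$ on $\supp\mu$.

It remains to fix a component $U$ and to show that $\mu$ vanishes over $W_1$. Note that $K\cap W=K\cap U$.

\textit{Step 2: there is no mass on the finite levels.} Suppose that $\mu^l\ne0$. It gives no mass to $t=0$ or $t=T$, so its support contains a point $(t_0,\sigma_0)$ with $0<t_0<T$. By Corollary \ref{levels}, the support is invariant under the local flow of $\partial_t+H_{E_l}$ in $(0,T)\times W$. It lies in $[0,T]\times(K\cap U)$, and $K_1\cap U$ is a compact subset of $W_1$. Hence the integral curve through $(t_0,\sigma_0)$ exists, and stays in $K$, for all $t\in(0,T)$. Thus $T\le T(2l+1)\le T_*$, which is a contradiction. By Lemma \ref{quantization}(1), we conclude that $\eps=0$ almost everywhere over $W_1$.

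\textit{Step 3: there is no mass at $\eps=0$.} Restrict $(T-t)\mu$ to $\rho\in W_1$, and let $\lambda$ be its image in the variables $(\rho,J)$. Since the family concentrates, Proposition \ref{transport} applies to $(T-t)\psi(\rho,J)$ for every $\psi\in C_0^\infty(W_1\times\RR^r)$. By Step 2, the terms on its left side which contain a factor $\eps$ vanish.

The right side vanishes too. Indeed, Corollary \ref{levels} and $\mu^l=0$ give $\mu^l_0=0$ for all $l$, so $\eps\mu_0=0$ over $W_1$. Therefore
$$\int(\cV_0+\kappa\cdot J)\psi\,d\lambda=0,\qquad\text{where }\cV_0=\sum_iJ_iD_i+(\kappa\cdot J)\,J\cdot\partial_J.$$
The support of $\lambda$ is a compact subset of $(K_1\cap U)\times\RR^r$, and it is invariant under $\cV_0$. By Lemma \ref{quantization}(2) and $Q\ge\frac14$, each of its points has $J=c(a)$ with $a\in[0,\infty)^n\setminus\{0\}$. In particular $J\ne0$ there.

If $\lambda\ne0$, its support contains a complete integral curve $(\rho(s),J(s))$ of $\cV_0$. Write $J(0)=c(a)$. The form of $\cV_0$ shows that $J(s)=y(s)J(0)$, where $y'=(\kappa\cdot J)y$. By compactness, $y$ is bounded above and below by positive constants. The curve $\sigma(s)=y(s)\rho(s)$ lies in $K$ and satisfies
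$$\sigma'(s)=\sum_iJ_i(s)H_{\gamma_i}=y(s)H_{a\cdot\beta}.$$
After reparametrization, it is a complete integral curve of $H_{a\cdot\beta}$. This contradicts (G2).
\end{proof}

\section{From high frequencies to observability}
Here we remove the frequency localization from Proposition \ref{high_freq}. The arguments are the standard ones of \cite{lebeau,bz,blr}.

\begin{lemma}\label{weak_obs}
Under the assumptions of Proposition \ref{high_freq}, there are $C,\lambda_0>0$ such that, for all $u_0\in L^2(M)$,
$$\|u_0\|^2\le C\int_0^T\|be^{-itP}u_0\|^2dt+C\|1_{[0,\lambda_0]}(P)u_0\|^2.$$
\end{lemma}

\begin{proof}
Choose a compact interval $I\subset(0,T)$ of length greater than $T_*$, and $\theta\in C_0^\infty(0,T)$ equal to $1$ near $I$. Let $\phi_k(\lambda)=\phi(2^{-k}\lambda)$, where $\phi\in C_0^\infty(\frac12,2)$ is real and $\sum_{k\in\ZZ}\phi_k^2=1$ on $(0,\infty)$. Put $u(t)=e^{-itP}u_0$. Then $b\phi_k(P)u=\phi_k(i\partial_t)(bu)$.

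The kernel of $\phi_k(i\partial_t)$ is $O\big(2^k(1+2^k|t-t'|)^{-2}\big)$, and $\|bu(t)\|\le C\|u_0\|$ for all $t\in\RR$. Hence $\phi_k(i\partial_t)((1-\theta)bu)$ is $O(2^{-k}\|u_0\|)$ on $I$. For large $k$, Proposition \ref{high_freq} on the interval $I$ gives
$$\|\phi_k(P)u_0\|^2\le C\|\phi_k(i\partial_t)(\theta bu)\|^2_{L^2(\RR\times M)}+C4^{-k}\|u_0\|^2.$$
We sum over $k\ge k_0$ and use Plancherel's theorem in $t$. For large $k_0$, the sum of the last terms is at most $\frac12\|u_0\|^2$ and can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general_thm}(2)]
By (\ref{decay}), the supremum (\ref{Tstar}) is finite and attained. For $T>T_*$, let
$$\cE_T=\{u_0\in L^2(M):\ be^{-itP}u_0=0\text{ for }0\le t\le T\}.$$
This space is finite dimensional by Lemma \ref{weak_obs}, and it decreases as $T$ increases. So there are $T_*<T_1<T_2\le T$ with $\cE_{T_1}=\cE_{T_2}$. For $0\le s\le T_2-T_1$ we have $e^{-isP}\cE_{T_2}\subset\cE_{T_1}=\cE_{T_2}$. Hence $\cE_{T_2}$ is invariant under the group, and is spanned by eigenfunctions. These vanish on $\omega$. Thus $\cE\subset\cE_T\subset\cE_{T_2}\subset\cE$.

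Suppose that (\ref{obs}) fails on $\cE^\perp$. Then there are unit vectors in $\cE^\perp$ for which the integral in (\ref{obs}) tends to zero. Any weak limit of these vectors lies in $\cE_T\cap\cE^\perp=\{0\}$. So both terms on the right side of Lemma \ref{weak_obs} tend to zero, which is a contradiction.
\end{proof}

\section{Contact manifolds}\label{contact_sect}
We return to the setting of the introduction.

\begin{proof}[Proof of Theorem \ref{main_thm}]
Multiply local orthonormal frames of $\ker\alpha$ by cutoffs whose squares sum to $1$. This writes $P$ as $\sum X_j^*X_j+V$. We have $\Sigma=\{\tau\alpha_x:\tau\ne0\}$, and (S) follows from the contact condition. For a local orthonormal frame,
$$\{\eta_j,\eta_k\}=-\tau\,d\alpha(X_j,X_k)\quad\text{on }\Sigma.$$
Hence $\beta=|\tau|\nu$, and $\Sigma_{\rm reg}$ is the part of $\Sigma$ over $M_{\rm reg}$.

The field $R_a$ is the contact vector field with $\alpha(R_a)=a\cdot\nu$. Its cotangent lift is tangent to $\Sigma$, where its Hamiltonian is $\tau\,a\cdot\nu$. So $H_{a\cdot\beta}$ projects to $\pm R_a$ on $\{\pm\tau>0\}$. Also, the normal geodesics of unit speed are, up to a constant change of speed, the projections of the integral curves of $H_p$ in $\{p=1\}$. The two definitions of $T(a)$, (G1) and (G2) therefore agree, and Theorem \ref{general_thm} applies.
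\end{proof}

\begin{lemma}\label{small_sets}
Every $x_0\in M_{\rm reg}$ has a neighbourhood $O\subset M_{\rm reg}$ such that {\rm(G1)} and {\rm(G2)} hold for all closed sets $F\subset O$.
\end{lemma}

\begin{proof}
Take coordinates $(x,y,\vartheta)$ centred at $x_0$ in which
\begin{equation}\label{darboux}
\alpha=d\vartheta+\tfrac12\sum_j(x_jdy_j-y_jdx_j).
\end{equation}
At $x_0$ we have $d\vartheta(R_a)=a\cdot\nu>0$. So $d\vartheta(R_a)\ge c|a|$ near $x_0$ for some $c>0$, and this gives (G2).

Let $\eta_1,\dots,\eta_{2n}$ now denote the symbols of the standard Heisenberg frame of $\ker\alpha$, so that $p=\sum g^{jk}\eta_j\eta_k$. Let $\tau$ be the symbol of $\partial_\vartheta$, and let $f$ be that of the dilation $Y=x\cdot\partial_x+y\cdot\partial_y+2\vartheta\partial_\vartheta$. Since $\{\eta_j,\tau\}=0$ and $\{\eta_j,f\}=\eta_j$, near $x_0$ we have
$$|H_p\tau|\le Cp,\qquad H_pf=2p-\sum(Yg^{jk})\eta_j\eta_k\ge p.$$
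On $\{p=1\}$ we also have $|\xi|\le C(1+|\tau|)$. Suppose that an integral curve of $H_p$ in $\{p=1\}$ stays over $O$ for all $s\ge0$. Along it,
$$f(0)+s\le f(s)\le C\big(1+|\tau(0)|+Cs\big)\sup_O|Y|.$$
This is impossible once $C^2\sup_O|Y|<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples_thm}]
Let $M$ be a compact quotient of the five-dimensional Heisenberg group, with the contact form (\ref{darboux}). It is a circle bundle over a four-torus. Let $\varphi$ be a nonconstant analytic function on the torus with values in $(1,2)$, and put
$$\nu_1=\frac1{1+3\varphi},\qquad\nu_2=\frac\varphi{1+3\varphi},\qquad g=\sum_{j=1}^2\nu_j^{-1}(dx_j^2+dy_j^2).$$
The frequencies of $g$ are $\nu_1$ and $\nu_2$. Their ratio is $\varphi$, so $M_{\rm reg}=M$.

The field $R_a$ is linear in $a$. We claim that $R_{(1,0)}$ and $R_{(0,1)}$ are linearly independent wherever $d\varphi\ne0$. Otherwise, for some constant $c$, the contact vector field with Hamiltonian $\nu_1(\varphi-c)$ would vanish at such a point. This forces $\varphi=c$ and $d\varphi|_{\ker\alpha}=0$ there, which is a contradiction. Fix a point $x_0$ with $d\varphi(x_0)\ne0$.

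For a compact set $\Gamma$, let $\Gamma_\epsilon$ be its closed $\epsilon$-neighbourhood. We indicate the dependence of $T(a)$ on the set by a subscript. Taking limits of orbit segments shows that $T_{\Gamma_\epsilon}(a)$ decreases to $T_\Gamma(a)$ as $\epsilon\to0$.

For (1), let $\Gamma$ be an orbit segment of $R_{2l+1}$ through $x_0$, of duration $s>0$. We take $s$ so small that $\Gamma$ is an embedded arc on which $d\varphi\ne0$, and that it lies in the neighbourhood $O$ of Lemma \ref{small_sets}. Let $l'\ne l$. If $2l'+1$ is not parallel to $2l+1$, then $R_{2l'+1}$ is nowhere tangent to $\Gamma$, so $T_\Gamma(2l'+1)=0$. If it is parallel, then coprimality gives $2l'+1=k(2l+1)$ for an odd integer $k\ge3$, so $T_\Gamma(2l'+1)\le s/3$.

By (\ref{decay}), applied to one fixed $\Gamma_{\epsilon_0}\subset O$, all but finitely many $l'$ satisfy $T_{\Gamma_\epsilon}(2l'+1)\le s/2$ for all $\epsilon\le\epsilon_0$. The remaining $l'\ne l$ satisfy this bound for small $\epsilon$. Since $T_{\Gamma_\epsilon}(2l+1)\ge s$, we may take $F=\Gamma_\epsilon$.

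For (2), note that $\nu_1+3\nu_2=1$, so $R_{(1,3)}=\partial_\vartheta$. Let $\Gamma$ be the fibre through $x_0$. It is a closed orbit of $R_{(1,3)}$, and $R_{(1,1)}$ is nowhere tangent to it. For $F=\Gamma_\epsilon$ with $\epsilon$ small, we thus have $T(1,1)<\delta$ and $T(1,3)=\infty$. By Theorem \ref{main_thm}(1), the estimate (\ref{obs}) fails for all $T$.
\end{proof}

\end{document}
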